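# Embedded constant mean curvature hypersurfaces without curvature assumptions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bellettini and Workman proved that a closed manifold with positive Ricci curvature contains an embedded hypersurface of any prescribed constant mean curvature λ ≠ 0. We show that every closed Riemannian manifold of dimension 3 to 7 contains a closed embedded one for all but finitely many λ. For an open dense set of metrics there are no exceptional values. In all dimensions, allowing the usual singular set, we obtain a dense set of λ, and every λ with Ric > −λ²/n.

## 1. Introduction

Let $(N^{n+1},g)$ be a smooth closed connected Riemannian manifold, $n\ge2$. Mean curvature is the trace of the second fundamental form $II$, and is positive for a Euclidean ball with its outward normal. Reversing the normal changes its sign, so we take $\lambda>0$.

Call a set *small* if it is empty (when $n\le6$) or has Hausdorff dimension at most $n-7$ (when $n\ge7$). A *λ-hypersurface* is a nonempty, connected, smooth, **embedded**, two-sided hypersurface $M$ of constant mean curvature λ, such that $\overline M\setminus M$ is small and $\mathcal H^n(M\cap B_r(x))\le Cr^n$ for all $x,r$. For $n\le6$ it is therefore closed. Stability and index refer to the form
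$$Q(\phi)=\int|\nabla\phi|^2-(|II|^2+\mathrm{Ric}(\nu,\nu))\phi^2=\int\phi J\phi,\qquad\phi\in C_c^\infty,$$
with no volume constraint.

**Known results.** For every $g$ and λ, min-max theory produces an *almost embedded* hypersurface of mean curvature λ, which may touch itself. This is due to Zhou–Zhu [ZZ] for $n\le6$, and to Dey [D] and Bellettini–Wickramasekera [BW2] in all dimensions. For $n=2$, Gaia–Li [GL] obtain branched immersions of bounded genus for almost every λ. To my knowledge, the best general results giving *embedded* hypersurfaces are these:

- all λ and all $n$, if $\mathrm{Ric}>0$ (Bellettini–Workman [BWo]);
- all sufficiently large λ (Pacard–Xu [PX]);
- for $n\le6$ and one fixed λ, a Baire-generic set of metrics depending on λ ([ZZ] combined with White [W], as observed in [BWo]).

**New results.** Let $\mathcal E(g)$ be the set of $\lambda>0$ for which $(N,g)$ contains no λ-hypersurface of index at most one. Put
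$$\lambda_*(g)=\Big(n\max\big\{0,-\min_{|v|=1}\mathrm{Ric}(v,v)\big\}\Big)^{1/2}.$$

**Theorem.**

**(A)** *If $2\le n\le6$, then $\mathcal E(g)$ is finite for every metric $g$.*

**(B)** *If $2\le n\le6$, then $\mathcal E(g)=\emptyset$ for all $g$ in a $C^\infty$-open and dense set of metrics.*

**(C)** *For all $n\ge2$ and all $g$, we have $\mathcal E(g)\subset(0,\lambda_*(g)]$. For $\lambda>\lambda_*(g)$ the hypersurface has index exactly one, its closure bounds an open set, and its singular set is finite if $n=7$. In particular $\mathcal E(g)=\emptyset$ if $\mathrm{Ric}\ge0$.*

**(D)** *For all $n\ge2$ and all $g$, the complement of $\mathcal E(g)$ is dense in $(0,\infty)$.*

Part (C) strictly contains the main theorem of [BWo]. The other parts assume nothing about curvature. I do not know whether $\mathcal E(g)$ can be nonempty.

**Method and credit.** Suppose there is no stable λ-hypersurface. We show that a self-touching mountain pass solution must then be stable. For $n\le6$ we show that only finitely many stable self-touching hypersurfaces of bounded area exist, counting all λ together.

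The idea of opening a neck at a touching point, while moving the hypersurface elsewhere, is from [BWo]. We replace their parallel hypersurfaces, which need $\mathrm{Ric}>0$, by descent with an obstacle, in the spirit of [MR, So]. Nested optimal sweepouts come from [CL, CLS]. Part (D) uses a second-order variant of Struwe's monotonicity trick [St].

## 2. Preliminaries

Let $\mathcal C$ be the space of sets of finite perimeter in $N$, modulo null sets, with distance $|E\triangle F|$. Continuity and local minimality refer to this distance. Write $\partial E$ for the support of the perimeter measure, and $[E,F]=\{G\in\mathcal C:E\subset G\subset F\}$. The functional
$$A(E)=A_\lambda(E)=P(E)-\lambda|E|$$
has compact sublevel sets and is submodular:
$$A(E\cap F)+A(E\cup F)\le A(E)+A(F).\tag{1}$$

A *λ-region* is an open set $\Omega\in\mathcal C$ with $0<|\Omega|<|N|$ and $\mathcal H^n(\partial\Omega\cap B_r(x))\le Cr^n$, which has the following structure at every $x\in\partial\Omega$ outside a small set. In a ball $B$ about $x$, the set $\Omega\cap B$ consists of one or two disjoint domains, its *local pieces*. Each piece is bounded in $B$ by a smooth embedded disc through $x$, with mean curvature λ for the outward normal.

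Let $Z$ be the closed set where this description fails. If there are two pieces, $x$ is a *touching point*. Touching points form an $\mathcal H^n$-null set, because the gap between the two discs has nonzero Hessian wherever it vanishes. The discs form a proper two-sided immersion $\Sigma\to N\setminus Z$.

A nonempty union of components of Ω is again a λ-region. The energy of a subset of Ω is additive over the components of Ω, and locally over the local pieces.

### Standard facts

See [Ma, Mo] for background.

**(F1)** If $E$ minimizes $A_\mu$ under compactly supported changes in an open set, then there $\partial E$ is smooth and embedded, with mean curvature μ, off a closed small set. If such minimizers converge to a smooth one, their boundaries converge locally smoothly.

**(F2)** If $B$ is small enough, a local piece $D$ is the unique minimizer of $A_\lambda$ under compactly supported changes in $B$. This follows by calibrating with a local foliation by discs of mean curvature λ. Computing energies in $B$ and using (1), we get
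$$A_\mu(G\cap D)\le A_\mu(G)\ \text{ if } \mu\le\lambda,\ G\setminus D\Subset B;\qquad A_\lambda(G\cup D)\le A_\lambda(G)\ \text{ if } D\setminus G\Subset B.\tag{2}$$

**(F3)** If $x\in\partial E$ and $A(E)\le A(E\cup B_r(x))$ for all small $r$, then $|B_r(x)\setminus E|\ge cr^{n+1}$ for small $r$.

**(F4)** Points have zero 2-capacity in an $n$-manifold. Under the area bound above, so do small singular sets. Hence the constant 1 may be used in the stability inequality of a λ-hypersurface or of Σ. Since $|II|^2\ge\lambda^2/n$, *stability implies $\lambda\le\lambda_*(g)$.*

### Cited theorems

A continuous path in $\mathcal C$ is *strictly continuous* if its perimeter is also continuous. By Reshetnyak's theorem this is continuity in the **F**-metric of min-max theory. Let $L$ be the infimum of $\max A\circ\gamma$ over strictly continuous paths γ from $\emptyset$ to $N$. These paths form one homotopy class in the sense of [Z, §1.1], since $\mathcal C$ is contractible. The isoperimetric inequality gives $L>0$.

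**(M)** ([ZZ], [Z], [D, §3].) *For every $n\ge2$ there is a λ-region Ω with $A(\Omega)=L$.*

The references state that $\partial\Omega$ is almost embedded off a small set, with bounded first variation and inward mean curvature vector of length λ. The monotonicity formula then gives the area bound. At a touching point, the maximum principle puts Ω on the two outer sides.

The following refinement is used only for (B).

**(M′)** *Let $n\le6$, and let $\gamma_i$ be paths as above with $\max A\circ\gamma_i\to L$. Then Ω can be chosen as a limit of sets $\gamma_{i_j}(t_j)$, with $i_j\to\infty$, whose energies tend to $L$.*

This is the form of the min-max theorem proved in [Z, Theorem 1.7]. It is stated there for generic prescribing functions. Genericity enters only through the regularity theory, which for a nonzero constant is that of [ZZ]; see [D, §3].

The next theorem is used only for $n\ge7$. A *classical singularity* is a point near which $\partial E$ consists of three or more $C^{1,\alpha}$ hypersurfaces meeting only along a common boundary, at least two of them transversally.

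**(R)** ([BW1, Theorem 1.1].) *Let $E$ be stationary for $A_\lambda$ in an open set $U$, with no classical singularities. Let $R$ be the set of points near which $\partial E$ is one smooth disc, or two tangent smooth discs lying on one side of each other. If $R$ is stable as an immersion, then $(\partial E\cap U)\setminus R$ is small, and it is discrete if $n=7$.*

In [BW1] it is also assumed that, where $\partial E$ consists of two distinct tangent $C^{1,\alpha}$ graphs, these coincide only on a null set. That is automatic here. At coincidence points $E$ has density 0 or 1, whereas by monotonicity $\mathcal H^n$-almost every point of $\partial E$ lies in the reduced boundary.

### Opening a neck

**Lemma 1.** *Let $w\ge0$. Suppose that, in normal coordinates on a fixed ball about $p$, the complement of $G$ is the region between two smooth graphs. Suppose the graphs coincide only on a null set and lie in $\{|x_{n+1}|\le C_0(w+|x'|^2)\}$. Then there are $r,c,C>0$, independent of $G$ and $w$, with*
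$$P(G\cup B_t(p))\le P(G)+Cw^n-ct^n\qquad(0\le t\le r).$$

*Proof.* Adding the ball creates perimeter at most $\mathcal H^n(\partial B_t\setminus G)\le C_1(w+t^2)t^{n-1}$. It removes $P(G;B_t)$, which is at least $c_1t^n$ when $C_2w\le t\le r$. In that range, take $r$ small and apply Young's inequality to $wt^{n-1}$. For $t\le C_2w$, both the created perimeter and $t^n$ are $O(w^n)$. ∎

At a touching point of a λ-region, the lemma applies with $w=0$.

## 3. Chains

A *δ-chain* is a finite sequence in $\mathcal C$ whose consecutive terms are at distance at most δ. Define
$$h(E,F)=h_\lambda(E,F)=\sup_{\delta>0}\ \inf\{\max_jA(E_j):(E_j)\text{ is a δ-chain from }E\text{ to }F\},$$
and put $W=W(\lambda)=h_\lambda(\emptyset,N)$. The function $h$ is symmetric, and
$$h(E,G)\le\max\{h(E,F),h(F,G)\},\qquad|h_\lambda-h_\mu|\le|\lambda-\mu|\,|N|.$$
A continuous path from $E$ to $F$ in $\{A\le a\}$ gives $h(E,F)\le a$. In particular $W\le\omega(g)$, where $\omega(g)$ is the supremum of the perimeters of the sublevel sets of a fixed Morse function.

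The next lemma is a version of the interpolation lemma of Pitts [P].

**Lemma 2.** *For every $\varepsilon>0$ there is $\delta>0$ with the following property. Any $E,F$ with $|E\triangle F|\le\delta$ are joined by a strictly continuous path in $[E\cap F,E\cup F]$ on which $A\le\max\{A(E),A(F)\}+\varepsilon$. Consequently $W=L$.*

*Proof.* Let $G$ minimize $A$ in $[E\cap F,E\cup F]$. By symmetry it suffices to join $E$ to $G$. We identify sets with their points of density one.

Fix a small $r$ such that spheres of radius at most $2r$ have area at most $\varepsilon/4$. Cover $N$ by $k$ balls of radius $r/2$. Move their centres slightly to distinct points $x_i$, such that every sphere of radius at most $2r$ about $x_i$ is null for $P(E;\cdot)+P(G;\cdot)$. This excludes only countably many centres, since distinct small spheres meet in $\mathcal H^n$-null sets. By the coarea formula, choose balls $B_i=B_{r_i}(x_i)$ with $r<r_i<2r$ and
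$$\mathcal H^n(\partial B_i\cap(E\triangle G))\le\delta/r.$$

Let $U$ run through the sets $B_1\cup\dots\cup B_{i-1}\cup B_t(x_i)$, for $0\le t\le r_i$ and $1\le i\le k$. Put
$$E_U=(G\cap U)\cup(E\setminus U),\qquad G_U=(E\cap U)\cup(G\setminus U).$$
Then
$$P(E_U)=P(G;U)+P(E;N\setminus\overline U)+\mathcal H^n(\partial U\cap(E\triangle G)).$$
No sphere carries perimeter, so the traces of $E$ and $G$ on the spheres vary continuously in $L^1$. Thus $E_U$ is a strictly continuous path from $E$ to $G$. Adding the analogous formula for $G_U$ gives
$$A(E_U)+A(G_U)\le A(E)+A(G)+2k\delta/r+\varepsilon/2.$$
Since $A(G_U)\ge A(G)$, we may take $\delta=\varepsilon r/(4k)$. ∎

**Lemma 3.** *Let $\mathcal F\subset\mathcal C$ be closed, $E\in\mathcal F$ and $\delta>0$. Some δ-chain in $\mathcal F\cap\{A\le A(E)\}$ joins $E$ to a local minimizer of $A|_{\mathcal F}$.*

*Proof.* The sets reachable from $E$ by such chains form a closed subset of the compact set $\mathcal F\cap\{A\le A(E)\}$. A minimizer of $A$ on this subset minimizes $A$ in its δ-neighbourhood in $\mathcal F$. ∎

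**Lemma 4.** *Suppose that for every $\delta>0$ there is a δ-chain from $\emptyset$ to $G$ in $[\emptyset,G]\cap\{A\le a+\delta\}$. Then there is an increasing family $(E_v)_{0\le v\le|G|}$ in $[\emptyset,G]$ with $|E_v|=v$ and $A(E_v)\le a$.*

*Proof.* We use the uncrossing argument of Bienstock–Seymour [BS]. Fix δ and the length $m$ of such a chain. Consider all sequences $\emptyset=E_0,\dots,E_m=G$ in $[\emptyset,G]\cap\{A\le a+\delta\}$ with $|E_j\setminus E_{j-1}|\le\delta$. By compactness, choose one that minimizes $\sum A(E_j)$ and, subject to that, minimizes $\sum|E_j|$.

For $1<j<m$ we have $A(E_{j-1}\cup E_j)\ge A(E_j)$, since otherwise the union could replace $E_j$. By (1), $A(E_{j-1}\cap E_j)\le A(E_{j-1})$. So the intersection can replace $E_{j-1}$, and minimality gives $E_{j-1}\subset E_j$.

We thus have an increasing δ-chain. For each rational $v\in(0,|G|)$, take its first term of volume at least $v$. Let $\delta\to0$ along a diagonal subsequence, and extend to all $v$ by continuity. ∎

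## 4. The structure of the mountain pass

Consider the hypothesis

> $(H_\lambda)$: there is no stable λ-hypersurface.

It holds if $\lambda\in\mathcal E(g)$. By (F4), it also holds if $\lambda>\lambda_*(g)$.

**Lemma 5.** *Let Ω be a λ-region.*

*(a) Assume $(H_\lambda)$. The only local minimizer of $A$ in $[\Omega,N]$ is $N$. Every local minimizer of $A$ in $\mathcal C$ is $\emptyset$ or $N$.*

*(b) Assume $(H_\mu)$, where $0<\mu\le\lambda$. Every local minimizer of $A_\mu$ in $[\emptyset,\Omega]$ is a union of components of Ω.*

*Proof.* (a) Let $F\ne N$ be a local minimizer in $[\Omega,N]$. At a touching point $p$ we have $|B_r(p)\setminus\Omega|=O(r^{n+2})$, so $p\notin\partial F$ by (F3). Near any other point of $N\setminus Z$, the set $F$ minimizes $A$ without constraint; on $\partial\Omega$ this follows from the second inequality in (2).

By (F1), $\partial F$ is smooth and embedded with mean curvature λ off a closed small set. Comparison with $F\cup B_r(x)$ gives the area bound. Hence a component $M$ of the regular part is a λ-hypersurface.

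Outward variations of $M$ are admissible, so $Q(\phi)\ge0$ for $\phi\ge0$. Since $Q(|\phi|)=Q(\phi)$, the hypersurface $M$ is stable. This contradicts $(H_\lambda)$. The same argument without the obstacle proves the second statement.

(b) Let $E$ be a local minimizer that is not a union of components, so that $P(E;\Omega)>0$. Inside Ω it is an unconstrained minimizer in small balls. Let $M$ be a component of the regular part of $\partial E\cap\Omega$. As in (a), $M$ is stable. Comparison with $E\cup(\Omega\cap B_r(x))$ gives the area bound.

It remains to show that $\overline M\cap\partial\Omega$ is small. Let $x\notin Z$ be a point of this set, and let $D$ be a local piece within which $M$ accumulates at $x$. By the first inequality in (2), $E\cap D$ is an unconstrained minimizer near $x$, so (F1) applies to it.

If $x$ were a regular point of $\partial(E\cap D)$, the strong maximum principle would give $\mu=\lambda$ and $\partial(E\cap D)=\partial D$ near $x$. This is impossible, since $M\cap D$ accumulates at $x$. So $x$ lies in the small singular set of $E\cap D$. Thus $M$ is a stable μ-hypersurface, a contradiction. ∎

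Lemmas 3 and 5 give the following.

**Corollary 6.** *Let Ω be a λ-region.*

*(a) Assume $(H_\lambda)$. If $G\supset\Omega$, then $h(G,N)\le A(G)$, by chains in $[\Omega,N]$.*

*(b) Assume $(H_\mu)$ with $0<\mu\le\lambda$, and let Ω be connected. If $G\subset\Omega$ and $A_\mu(G)<A_\mu(\Omega)$, then $h_\mu(\emptyset,G)\le A_\mu(G)$, by chains in $[\emptyset,\Omega]$.*

**Proposition 7.** *Assume $(H_\lambda)$. There is a connected λ-region Ω with $A(\Omega)\le W$. Every such region satisfies one of the following:*

*(i) Σ is embedded, connected and of index one;*

*(ii) Σ is stable, and each of its components touches itself.*

*Proof.* By (M) and Lemma 2 there is a λ-region of energy $W>0$. At least one of its components has energy at most $W$.

Now let Ω be any connected λ-region with $A(\Omega)\le W$.

*Claim.* There are no continuous families $\Omega_s^-\subset\Omega\subset\Omega_s^+$, $0\le s\le1$, which start at Ω, satisfy $A(\Omega^\pm_s)<A(\Omega)$ for $s>0$, and differ from Ω only in two disjoint compact sets $K^\pm$.

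Suppose there are. The sets $\Omega_{s,t}=\Omega_s^-\cup(\Omega_t^+\setminus\Omega)$ satisfy
$$A(\Omega_{s,t})=A(\Omega_s^-)+A(\Omega_t^+)-A(\Omega).$$
Let $(s,t)$ run along the segments from $(1,0)$ to $(1,1)$ to $(0,1)$. This joins $\Omega_1^-$ to $\Omega_1^+$. Applying Corollary 6 at the two ends gives
$$W\le\max\{A(\Omega_1^-),A(\Omega_1^+)\}<A(\Omega)\le W.$$
This contradiction proves the claim.

Let $0\le\phi\in C_c^\infty(\Sigma)$. Pushing Σ inward by $s\phi$ gives, for small $s$, a subset of Ω with energy
$$A(\Omega)+\tfrac12s^2Q(\phi)+o(s^2).$$
This remains true if the support contains touching points, because there the two sheets move into disjoint local pieces. If there are no touching points, the same expansion holds for outward pushes.

*Suppose there is a touching point $p$.* If Σ is unstable, (F4) gives $\phi\ge0$ with $Q(\phi)<0$ that vanishes near both preimages of $p$. The inward push by φ, together with the family $\Omega\cup B_t(p)$ for small $t$ (Lemma 1), contradicts the claim. So Σ is stable. By $(H_\lambda)$ none of its components is embedded. This is (ii).

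*Suppose there is no touching point.* Each component of Σ is a λ-hypersurface, and so is unstable. If (i) fails, there are $\phi_1,\phi_2\ge0$ with disjoint compact supports and $Q(\phi_i)<0$. This is clear if Σ is disconnected. If Σ is connected with index at least two, truncate and smooth the positive and negative parts of a second Dirichlet eigenfunction on a large connected domain. Pushing inward by $\phi_1$ and outward by $\phi_2$ contradicts the claim. ∎

**Proof of (C).** If $\lambda>\lambda_*(g)$, then (F4) gives $(H_\lambda)$ and excludes (ii). So (i) holds.

It remains to show that $Z$ is finite when $n=7$. By the area bound and a cutoff argument, Ω is stationary across $Z$. There are no classical singularities, as these would form an $(n-1)$-dimensional subset of $Z$. Each point of $Z$ has a neighbourhood in which Σ is stable, since otherwise there would be infinitely many disjoint unstable annuli around it. Now apply (R). ∎

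## 5. Finitely many exceptional values

In Sections 5 and 6 we assume $n\le6$.

Call a two-sided immersion $f$ with unit normal ν *non-crossing* if the following holds whenever $f(x)=f(y)$ with $x\ne y$. We have $\nu(x)=-\nu(y)$, and near that point the sheet through $y$ lies weakly on the $\nu(x)$-side of the sheet through $x$. Boundaries of λ-regions are non-crossing.

Suppose two different sheets of a non-crossing immersion are graphs $a,b$ over the same coordinate disc. If both normals point up, the graphs are disjoint. If the normal of $a$ points up and that of $b$ points down, then $\{a>b\}$ is open and closed, so
$$a\le b\ \text{ everywhere},\quad\text{or}\quad a>b\ \text{ everywhere}.\tag{3}$$
For any two graphs with these opposite normals and with mean curvature $\lambda>0$, the maximum principle gives
$$a\ge b\ \Longrightarrow\ a>b.\tag{4}$$

Put $\Lambda(g)=\omega(g)+\lambda_*(g)|N|$, a continuous function of $g$. Let $\mathcal T(g)$ be the set of immersions of closed connected $n$-manifolds, up to reparametrization, that are non-crossing, non-injective and stable, and have some positive constant mean curvature and area at most $\Lambda(g)$.

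If $\lambda\in\mathcal E(g)$, then case (ii) of Proposition 7 holds. Moreover $P(\Omega)\le W+\lambda|N|\le\Lambda(g)$ by (F4). Hence:
$$\text{if }\lambda\in\mathcal E(g),\text{ every component of Σ in Proposition 7 belongs to }\mathcal T(g).\tag{5}$$
So (A) will follow once we show that $\mathcal T(g)$ is finite.

**Lemma 8.** *Let $f:\Sigma\to(N,g)$ be a closed, connected, two-sided, stable immersion with constant mean curvature, possibly zero. Let $g_j\to g$ and $u_j,u_j'\to0$ smoothly, with $u_j\not\equiv u_j'$. Suppose the $g$-normal graphs of $u_j$ and $u_j'$ over $f$ have constant mean curvatures for $g_j$, not necessarily equal. Then $u_j'-u_j$ has no zero for large $j$.*

*Proof.* Let $w_j=(u_j'-u_j)/\|u_j'-u_j\|_\infty$. Subtracting the two equations gives $J_jw_j=m_j$, where $m_j$ is a constant and the coefficients of the linear operator $J_j$ converge smoothly to those of $J$. Testing against the positive first eigenfunction of $J$ shows that $m_j$ is bounded.

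By Schauder estimates, every subsequence of $(w_j)$ has a further subsequence converging in $C^2$ to some $w\not\equiv0$, with $Jw=m$ constant. If the first eigenvalue of $J$ is zero, then $m=0$ and $w$ is a first eigenfunction. If it is positive, then $w=mJ^{-1}1$, and $J^{-1}1>0$ by the maximum principle. In both cases $w$ has no zero. ∎

**Lemma 9.** *If $g_j\to g$ smoothly and $f_j\in\mathcal T(g_j)$, then a subsequence converges smoothly to a member of $\mathcal T(g)$.*

*Proof.* The mean curvatures $\lambda_j$ are bounded by (F4). The second fundamental forms are bounded too. Otherwise, blowing up at a curvature maximum and using monotonicity would give a nonflat, properly immersed, two-sided stable minimal hypersurface in $\mathbb R^{n+1}$ with Euclidean area growth. For $n\le6$ none exists ([SSY], [B, Theorem 1]).

After passing to a subsequence and reparametrizing, $f_j$ is therefore the $g$-normal graph of $u_j\to0$ over a closed, connected, stable immersion $f:\Sigma\to N$ of constant mean curvature $\lambda\ge0$. Taking a limit of touching points, $f$ has a double point with opposite normals. It has no transversal self-intersection, since this would persist in $f_j$.

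*The map $(f,\nu)$ is injective.* Two sheets of $f$ with a common point and a common normal are limits of disjoint graphs. They therefore coincide locally, by the strong maximum principle. So $(f,\nu)$ is a covering of its image. Since $f_j$ is non-crossing, $u_j$ takes distinct values on each fibre. This orders the sheets of the covering, which is therefore trivial. As Σ is connected, there is only one sheet.

*We have $\lambda>0$.* Suppose $\lambda=0$. By (3) and the strong maximum principle, sheets that meet with opposite normals also coincide locally. So $\Gamma=f(\Sigma)$ is an embedded minimal hypersurface. Since $f$ is not injective, $(f,\nu)$ identifies Σ with the whole unit normal bundle of Γ.

Let σ be the involution of Σ that reverses the normal. The graph of $u_j'=-u_j\circ\sigma$ is $f_j\circ\sigma$ with its normal reversed, so it has mean curvature $-\lambda_j\ne\lambda_j$. By Lemma 8, $u_j(x)\ne-u_j(\sigma x)$ for all $x$. In the tubular neighbourhood of Γ this says that $f_j$ is injective, a contradiction.

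Finally, (3) and (4) show that $f$ is non-crossing. The area bound passes to the limit. ∎

**Lemma 10.** *Let $g_j\to g$ smoothly. Let $f_j,f_j'$ be non-crossing, non-injective immersions with constant mean curvatures for $g_j$, both converging smoothly to $f\in\mathcal T(g)$. Then for large $j$ they agree up to reparametrization.*

*Proof.* Write them as graphs of $u_j$ and $u_j'$ over $f$. If the conclusion fails, Lemma 8 lets us assume $u_j<u_j'$ along a subsequence.

Choose touching points of $f_j$. After passing to a further subsequence, they converge to a touching point of $f$. Over a fixed disc around that point, write the two sheets of $f$, $f_j$, $f_j'$ as $(a,b)$, $(a_j,b_j)$, $(a_j',b_j')$. In each pair the normal of the first sheet points up.

Since $u_j<u_j'$, we have $a_j'>a_j$ and $b_j'<b_j$. So $a_j'>b_j'$ at the touching point of $f_j$, and hence on the whole disc by (3). In the limit $a\ge b$, with equality at the centre. This contradicts (4). ∎

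**Proof of (A).** By Lemma 9, an infinite sequence of distinct members of $\mathcal T(g)$ would have a subsequence converging to some $f\in\mathcal T(g)$. This contradicts Lemma 10 with $g_j=g$ and $f_j'=f$. So $\mathcal T(g)$ is finite. By (5), so is $\mathcal E(g)$. ∎

## 6. Generic metrics

Let $\mathcal G$ be the set of metrics $g$ for which every member of $\mathcal T(g)$ is *strictly stable*, meaning that the first eigenvalue of $J$ is positive.

**Lemma 11.** *$\mathcal G$ is open and dense.*

*Proof.* Openness follows from Lemma 9.

Given $g$, let $\mathcal T(g)=\{f_1,\dots,f_k\}$. By unique continuation, no two of these share an open piece. So there are disjoint small balls $B_i$ such that $B_i$ meets the image of $f_i$ in one embedded disc and misses the other images. Let $d_i$ be the signed distance to that disc. Choose $0\le\chi_i\in C_c^\infty(B_i)$, not identically zero on the disc, and put
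$$g_s=\exp\Big(2s\sum_i\chi_id_i^2\Big)g.$$

The metric is unchanged to first order along each $f_i$, so $f_i$ keeps its mean curvature. The conformal change formula for Ric gives
$$Q_{g_s}(\phi)=Q_g(\phi)+2ns\int\chi_i\phi^2.$$
Thus $f_i$ is strictly stable for $s>0$. By Lemmas 9 and 10, $\mathcal T(g_s)\subset\{f_1,\dots,f_k\}$ for small $s$. Hence $g_s\in\mathcal G$ for small $s>0$. ∎

**Lemma 12.** *Assume $(H_\lambda)$. There is a connected λ-region Ω with $A(\Omega)=W$ that is joined to $\emptyset$ by a continuous path in $[\emptyset,\Omega]\cap\{A\le W\}$.*

*Proof.* We first record a consequence of (M′).

(∗) *If γ is a continuous path in $\{A\le W\}$ from $\emptyset$ to a set $G$ with $h(G,N)<W$, then γ passes through a λ-region of energy $W$.*

To see this, sample γ by finer and finer chains. Append finer and finer chains from $G$ to $N$ whose energies are at most a fixed number below $W$, and interpolate by Lemma 2. The maximal energies of the resulting paths tend to $W$. Sets on them whose energies tend to $W$ approach the compact image of γ. So (M′) gives (∗).

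By the isoperimetric inequality, the nonempty sets with $A\le0$ have volume bounded below. They therefore form a compact set $\mathcal K$, which contains $N$. A sufficiently fine chain in $\{A\le0\}$ cannot leave $\mathcal K$. So Lemmas 3 and 5(a) give $h(G,N)\le0$ for every $G\in\mathcal K$.

Lemma 4 gives an increasing path $E_v$ from $\emptyset$ to $N$ in $\{A\le W\}$. Let $v_*$ be the least $v$ for which $E_v$ contains a member of $\mathcal K$. Choose $G\in\mathcal K$ minimizing $A$ in $[\emptyset,E_{v_*}]$. By (1), the path
$$\gamma(v)=E_v\cap G,\qquad0\le v\le v_*,$$
lies in $\{A\le W\}$. By (∗), some $\Omega=\gamma(u)$ is a λ-region of energy $W$. Since $A(G)\le 0<W$, we have $u<v_*$. So every nonempty subset of Ω has positive energy.

Suppose $\Omega=\Omega_1\sqcup\Omega_2$, where both are nonempty unions of components. Put $v_i=\inf\{v:|\gamma(v)\cap\Omega_i|>0\}$, and label the two sets so that $v_2\le v_1$. Whenever $\gamma(v)\cap\Omega_1$ is nonempty, so is $\gamma(v)\cap\Omega_2$. By additivity, $A(\gamma(v)\cap\Omega_1)<W$ for all $v\le u$. Also $h(\Omega_1,N)\le A(\Omega_1)<W$ by Corollary 6(a). The path $\gamma(v)\cap\Omega_1$ contradicts (∗). So Ω is connected. ∎

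**Lemma 13.** *If every boundary component of a λ-region Ω is strictly stable, then $A(E)>A(\Omega)$ for all $E\subset\Omega$ with $|\Omega\setminus E|$ positive and sufficiently small.*

*Proof.* Separating the sheets at touching points makes $\Omega\cup\Sigma$ a compact manifold with boundary. Let $\phi=J^{-1}1>0$. The inward graphs of $s\phi$ foliate a collar of Σ and have mean curvature $\lambda-s+O(s^2)$. Let $\nu_s$ be their outward unit normals.

Cutting off $(1-s^3)\nu_s$ gives a smooth vector field $X$ with $X=\nu$ on Σ and $|X|<1$ in Ω. Moreover $\operatorname{div}X<\lambda$ on $\Omega\setminus K$, for some smooth open set $K\Subset\Omega$. Choose $\epsilon>0$ with $|X|\le1-\epsilon$ on $K$. For $S=\Omega\setminus E$, the divergence theorem gives
$$A(E)-A(\Omega)\ge\epsilon P(S;K)+\int_S(\lambda-\operatorname{div}X).$$
By the relative isoperimetric inequality in $K$, for small $|S|$ the right side is at least
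$$c|S\cap K|^{n/(n+1)}-C|S\cap K|+\int_{S\setminus K}(\lambda-\operatorname{div}X).$$
This is positive when $|S|$ is positive and small. ∎

**Proof of (B).** Suppose $g\in\mathcal G$ and $\lambda\in\mathcal E(g)$. Take Ω from Lemma 12. By (5), its boundary components lie in $\mathcal T(g)$, so they are strictly stable. The path in Lemma 12 then contradicts Lemma 13. So $\mathcal E(g)=\emptyset$ on the open dense set $\mathcal G$. ∎

## 7. Density in all dimensions

We prove (D). By (A) we may assume $n\ge7$. Suppose $\mathcal E(g)$ contains an open interval $I$. Then $(H_\mu)$ holds for all $\mu\in I$.

Minimize $W(\mu)+K(\mu-\mu_0)^2$ over a compact subinterval centred at some $\mu_0\in I$. Since $W$ is continuous, for large $K$ the minimum is attained at an interior point λ. So there is $a\in\mathbb R$ with
$$W(\lambda+t)\ge W(\lambda)-at-Kt^2\qquad\text{for small }|t|.\tag{6}$$
Fix this λ and write $W=W(\lambda)$. Let Ω be given by Proposition 7, and put $V=|\Omega|$. Since $\lambda\in\mathcal E(g)$, the region Ω has a touching point $p$.

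**Step 1: a nested path inside Ω.** Let $\mu\in I$ with $\mu<\lambda$. Pushing a small disc of Σ inward decreases $A_\mu$ to first order. By Corollary 6(b), there are arbitrarily fine chains from $\emptyset$ to Ω in $[\emptyset,\Omega]$ on which $A_\lambda\le A_\mu\le A_\mu(\Omega)$.

Let $\mu\uparrow\lambda$. With Corollary 6(a) this gives $W\le A(\Omega)$, so $A(\Omega)=W$. Lemma 4, with the parameter reversed, gives a decreasing family $F_v\subset\Omega$ with
$$|\Omega\setminus F_v|=v,\qquad A(F_v)\le W\qquad(0\le v\le V).$$

**Step 2: $a\ge V$.** Fix $0<\eta<V$. We claim that some continuous path in
$$\{G\subset\Omega:\ A(G)\le W,\ |G|\ge V-\eta\}$$
joins Ω to a set of energy less than $W$.

Suppose not, and put $E=F_{\eta/2}$. Then $A(E)=W$. Let $G$ minimize $A$ in $[E,\Omega]$. By (1), the path $G\cup F_v$, $0\le v\le\eta/2$, from Ω to $G$ has energy at most $W$. Hence $A(G)=W$, and so $E$ minimizes $A$ in $[E,\Omega]$.

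Let $D$ be a local piece of Ω in a small ball $B$, or let $D=B$ be a small ball inside Ω. We check the hypotheses of (R) for $E\cap D$ in $B$.

- *It minimizes $A$ among supersets*, under compactly supported changes in $B$. This follows from (2) and the minimality of $E$ in $[E,\Omega]$.
- *It is stationary.* Otherwise a flow $\Phi_t$ supported in $B$ decreases its energy to first order. Replace $E\cap D$ by $\Phi_t(E\cap D)\cap D$. By (2), this continues the path $(F_v)_{v\le\eta/2}$ to sets of energy less than $W$, which we excluded.
- *It has no classical singularity.* Around one, the sectors alternate between the set and its complement, so at least two belong to the complement. Since two of the sheets are transversal, one complementary sector has angle less than π. Filling in its edge at a small scale ρ saves perimeter at least $c\rho^n$. This contradicts the first point.
- *It has no point with two distinct tangent smooth discs.* There the maximum principle would put the complement between the discs, contradicting (F3).
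- *Its regular part is stable*, by the first point and $Q(|\phi|)=Q(\phi)$.

By (R), $\partial(E\cap D)$ is smooth and embedded in $B$ off a small set. The proof of Lemma 5(b) needs only this regularity and minimality in $[E,\Omega]$. Since Ω is connected, $P(E;\Omega)>0$, so that proof yields a stable λ-hypersurface. This contradicts $(H_\lambda)$ and proves the claim.

Let $G$ be the endpoint of the path in the claim. Corollary 6(b) gives $h(\emptyset,G)\le A(G)<W$. On that path, and on the chains from Ω to $N$ given by Corollary 6(a), we have $A\le W$ and volume at least $V-\eta$. Therefore, for small $\epsilon>0$,
$$W(\lambda+\epsilon)\le W-\epsilon(V-\eta).$$
By (6), $a\ge V-\eta$. Now let $\eta\to0$.

**Step 3: a cheaper path for smaller mean curvature.** Let $D_\pm$ be the local pieces at $p$. Let $B'$ be a ball about $p$, compactly contained in the ball of (F2). For small $v>0$, let $G_v$ minimize $A$ in $[F_v\setminus B',\Omega]$. Then $A(G_v)\le W$. If Ω is a minimizer then so is $F_v$, so we may choose $G_v$ with
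$$w:=|\Omega\setminus G_v|>0.$$

Any limit of $G_v$ as $v\to0$ agrees with Ω outside $B'$ and has energy at most $W$. By the uniqueness in (F2), it equals Ω. Thus $w\to0$.

By (2), the sets $G_v\cap D_\pm$ are unconstrained minimizers in $B'$. By (F1), near $p$ their boundaries are inward graphs over $\partial D_\pm$ of functions $u_\pm\ge0$ that tend smoothly to zero. These graphs and $\partial D_\pm$ all have mean curvature λ. So $u_\pm$ solve homogeneous, uniformly elliptic linear equations with bounded coefficients. Harnack's inequality gives
$$u_\pm\le C\int u_\pm\le C'w$$
on a fixed smaller ball.

Lemma 1 therefore applies to $G_v$ with this $w$. There are $r,\kappa>0$, independent of $v$, such that for small $v$ and every $\mu>0$,
$$A_\mu(G_v\cup B_t(p))\le A_\mu(G_v)+Cw^n\quad(0\le t\le r),$$
$$\max\{A(G_v\cup B_r(p)),\ A(\Omega\cup B_r(p))\}\le W-2\kappa.$$
The two sets in the last line are at distance at most $w$. Lemma 2 and Corollary 6(a) give $h_\lambda(G_v\cup B_r(p),N)\le W-\kappa$ for small $v$.

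Put $\epsilon=w^{3/2}$ and $\mu=\lambda-\epsilon$. For small $v$ we have $\mu\in I$ and $h_\mu(G_v\cup B_r(p),N)<W$. Also
$$A_\mu(G_v)\le W+\epsilon(V-w)<A_\mu(\Omega),$$
so $h_\mu(\emptyset,G_v)\le A_\mu(G_v)$ by Corollary 6(b). Going from $\emptyset$ to $G_v$, then to $G_v\cup B_r(p)$, then to $N$, we obtain
$$W(\lambda-\epsilon)\le W+\epsilon V-\epsilon w+Cw^n\le W+\epsilon V-\epsilon^{5/3}+C\epsilon^2.$$

On the other hand, (6) and Step 2 give $W(\lambda-\epsilon)\ge W+\epsilon V-K\epsilon^2$. These two bounds are incompatible as $\epsilon\to0$. This proves (D). ∎

## References

[B] C. Bellettini, *Extensions of Schoen–Simon–Yau and Schoen–Simon theorems via iteration à la De Giorgi*, Invent. Math. (2025); arXiv:2310.01340.

[BS] D. Bienstock, P. Seymour, *Monotonicity in graph searching*, J. Algorithms 12 (1991).

[BW1] C. Bellettini, N. Wickramasekera, *Stable prescribed-mean-curvature integral varifolds of codimension 1: regularity and compactness*, arXiv:1902.09669.

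[BW2] C. Bellettini, N. Wickramasekera, *The inhomogeneous Allen–Cahn equation and the existence of prescribed-mean-curvature hypersurfaces*, arXiv:2010.05847.

[BWo] C. Bellettini, M. Workman, *Embeddedness of min-max CMC hypersurfaces in manifolds with positive Ricci curvature*, arXiv:2212.09605.

[CL] G. Chambers, Y. Liokumovich, *Existence of minimal hypersurfaces in complete manifolds of finite volume*, Invent. Math. 219 (2020).

[CLS] O. Chodosh, Y. Liokumovich, L. Spolaor, *Singular behavior and generic regularity of min-max minimal hypersurfaces*, arXiv:2007.11560.

[D] A. Dey, *Existence of multiple closed CMC hypersurfaces with small mean curvature*, J. Differential Geom. 125 (2023); arXiv:1910.00989.

[GL] F. Gaia, X. Li, *Existence of constant mean curvature surfaces with controlled topology in 3-manifolds*, arXiv:2602.16635.

[Ma] F. Maggi, *Sets of Finite Perimeter and Geometric Variational Problems*, Cambridge University Press, 2012.

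[Mo] F. Morgan, *Regularity of isoperimetric hypersurfaces in Riemannian manifolds*, Trans. Amer. Math. Soc. 355 (2003).

[MR] L. Mazet, H. Rosenberg, *Minimal hypersurfaces of least area*, J. Differential Geom. 106 (2017).

[P] J. Pitts, *Existence and Regularity of Minimal Surfaces on Riemannian Manifolds*, Princeton University Press, 1981.

[PX] F. Pacard, X. Xu, *Constant mean curvature spheres in Riemannian manifolds*, Manuscripta Math. 128 (2009).

[So] A. Song, *Embeddedness of least area minimal hypersurfaces*, J. Differential Geom. 110 (2018).

[SSY] R. Schoen, L. Simon, S.-T. Yau, *Curvature estimates for minimal hypersurfaces*, Acta Math. 134 (1975).

[St] M. Struwe, *The existence of surfaces of constant mean curvature with free boundaries*, Acta Math. 160 (1988).

[W] B. White, *Generic transversality of minimal submanifolds and generic regularity of two-dimensional area-minimizing integral currents*, arXiv:1901.05148.

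[Z] X. Zhou, *On the multiplicity one conjecture in min-max theory*, Ann. of Math. 192 (2020); arXiv:1901.01173.

[ZZ] X. Zhou, J. Zhu, *Min-max theory for constant mean curvature hypersurfaces*, Invent. Math. 218 (2019).
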